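\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\A{{\mathcal A}}
\def\C{{\mathcal C}}

\title{\textsc{Tight Bounds for the Number of\\ Simple Drawings of a Graph}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a simple drawing of a graph, any two edges have at most one point in
common, as do two pseudolines in an arrangement. Let $T(G)$ be the number of
simple drawings of $G$, where drawings with the same pairs of crossing edges
are identified. For graphs with $n$ vertices and $m$ edges, Kyn\v{c}l (2013)
bounded $\log T(G)$ by $O(mn^{1/2}\log n)$ in the sparse range and by
$O(n^2\log(m/n))$ in the dense range. We show that
$\log T(G)=O(m^{2/3}n^{2/3})$ for every graph. This order is attained by every
large graph with no isolated vertices and maximum degree $O(\sqrt m)$. In
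particular, the number of intersection graphs of $n$ pseudo-segments is
$2^{\Theta(n^{4/3})}$. The previous bounds were $2^{O(n^{3/2}\log n)}$, due to
Kyn\v{c}l, and $2^{\Omega(n^{4/3})}$, due to Fox, Pach and Suk (2024). The
proof reduces the problem to counting partially specified pseudoline
arrangements.

\medskip\noindent
\textbf{\small Keywords}: counting, simple drawing, pseudo-segment,
pseudoline arrangement, recursive encoding.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Arrangements and drawings.}
An \emph{arrangement of pseudolines} is a finite family of graphs of
continuous functions $\mathbb R\to\mathbb R$, any two of which meet exactly
once and cross there. Unless stated otherwise, no three have a common point.
The number $B_n$ of nonisomorphic arrangements of $n$ pseudolines is
$2^{\Theta(n^2)}$~\cite{Kn92}. Dumitrescu and Mandal~\cite{DM20} proved
$\log B_n\ge0.2083\,n^2$ for large $n$ by perturbing the multiple crossings of
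a grid of lines. Later work gave
$0.2721\,n^2\le\log B_n\le0.6496\,n^2$~\cite{CDFS24,Da25}. Dumitrescu and
Mandal pointed to drawings of graphs as a further target for such methods.
There even the order of the exponent is in question, and this is the problem
we address.

A drawing of a graph is \emph{simple} if its edges are simple curves that pass
through no vertex, and any two edges share at most one point, which is a
common endpoint or a proper crossing. Two simple drawings of a labeled graph
$G$ are \emph{weakly isomorphic} if the same pairs of edges cross in both. Let
$T(G)$ be the number of weak isomorphism classes. The edges in a simple
drawing of a matching are called \emph{pseudo-segments}. Thus, for a matching
with $n$ edges, $T(G)$ is the number of labeled intersection graphs of $n$
pseudo-segments.

\paragraph{Upper bounds on the number of drawings.}
Pach and T\'oth~\cite{PT06} showed that there are $2^{o(n^2)}$ intersection
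graphs of $n$ pseudo-segments and that $\log T(K_n)=O(n^2\log n)$. For a graph
with $n$ vertices and $m$ edges, Kyn\v{c}l~\cite{Ky13} proved
\[
\log T(G)=\begin{cases}O(mn^{1/2}\log n)&\text{if }m\le n^{3/2},\\
O(n^2\log(m/n))&\text{if }m>n^{3/2},\end{cases}
\]
and he obtained $n^2\alpha(n)^{O(1)}$ for complete graphs, where $\alpha$ is
the inverse Ackermann function. For pseudo-segments his bound is
$O(n^{3/2}\log n)$. Fox, Pach and Suk~\cite{FPS24} lowered it to
$O(n^{4/3}\log^2n)$ in the special case of $x$-monotone curves.

\paragraph{Lower bounds on the number of drawings.}
Pach and T\'oth proved $\log T(K_n)=\Omega(n^2)$, and Kyn\v{c}l proved
$\log T(G)=\Omega(m+n\log n)$ under mild conditions on $G$. Fox, Pach and Suk
used configurations with many point--line incidences to construct
$2^{\Omega(n^{4/3})}$ intersection graphs of $x$-monotone pseudo-segments.

\paragraph{Our results.}
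We show that the exponent is given by the Szemer\'edi--Trotter function at all
densities, with no logarithmic factor.

\begin{theorem}\label{thm:upper}
For every graph $G$ with $n$ vertices and $m$ edges,
$T(G)\le2^{O(m^{2/3}n^{2/3})}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $K$ there is a $c>0$ such that the following holds for large $n$. If
$G$ has $n$ vertices, $m$ edges, no isolated vertex, and maximum degree at
most $K\sqrt m$, then $T(G)\ge2^{c\,m^{2/3}n^{2/3}}$.
\end{theorem}

A $d$-regular graph satisfies $d\le\sqrt{2m}$, so both theorems apply to it.

\begin{corollary}
The number of intersection graphs of $n$ pseudo-segments is
$2^{\Theta(n^{4/3})}$. More generally, $\log T(G)=\Theta(d^{2/3}n^{4/3})$ for
every $d$-regular graph $G$ on $n$ vertices, uniformly for $1\le d<n$.
\end{corollary}

The upper bound is new for $x$-monotone pseudo-segments as well. It rests on
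an extension of the estimate $B_n=2^{O(n^2)}$ to arrangements of which only
some faces are recorded. The \emph{sign vector} of a face lists the
pseudolines that pass below it.

\begin{theorem}\label{thm:faces}
For $n\ge2$, the number of sets of at most $a$ sign vectors that occur
together in some arrangement of $n$ labeled pseudolines is at most
$2^{O(a^{2/3}n^{2/3}+n\log n)}$.
\end{theorem}

Theorems~\ref{thm:lower}, \ref{thm:faces} and~\ref{thm:upper} are proved in
Sections~\ref{sec:lower}, \ref{sec:faces} and~\ref{sec:upper}, respectively.

\paragraph{Outline of the proof.}
We encode the homotopy classes of the edges. A disk containing the drawing can
be cut, with only $O(m)$ crossings, into two disks that each contain at most
$3n/4$ vertices. The pieces of edges that end at a vertex are encoded
recursively. The other pieces are chords of a disk. They extend to
pseudolines, so Theorem~\ref{thm:faces} applies to them.

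It remains to say which pieces form an edge. Doing this one piece at a time
would cost about $m\log n$ bits, which is too much for dense graphs. We
instead treat all edges at a vertex together. Their pieces do not cross, and
noncrossing families are rare enough to have short descriptions.

\paragraph{Related work.}
Fox, Pach and Suk~\cite{FPS24} also separate the curves that pass through a
region from those that end in it; their regions are vertical strips. Our cut
uses the spanning tree method of Lipton and Tarjan~\cite{LT79}.
Kyn\v{c}l~\cite{Ky13} encoded drawings one star at a time, describing disjoint
curves by the sizes of parallel bundles. The proof of Theorem~\ref{thm:faces}
combines Chazelle's hierarchical cuttings~\cite{Ch93} with a counting version
of the two-dimensional fractional cascading of Chan and Zheng~\cite{CZ22}. The
use of a crossing lemma to count noncrossing families goes back to Ajtai,
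Chv\'atal, Newborn and Szemer\'edi~\cite{ACNS82}; we use the procedure of
Kleitman and Winston~\cite{KW82}. The crossing lemma that we need is a version
of a theorem of Hubard and Parlier~\cite{HP24}, and the Appendix proves it
directly.

\paragraph{Notation and facts used.}
Logarithms are binary. An object is \emph{specified with $k$ bits} if a decoder
can recover it from $k$ bits together with what was specified earlier. Curves
are piecewise linear and in general position unless stated otherwise. We use
four standard facts; see~\cite{FG17} for background.
\begin{itemize}\itemsep1pt
\item[(F1)] Since $B_s=2^{O(s^2)}$, the set of all sign vectors of an
arrangement of $s$ labeled pseudolines can be specified with $O(s^2)$ bits.
\item[(F2)] By the zone theorem~\cite{BEPY91}, an arrangement of $s$
pseudolines satisfies $\sum_f|f|^2=O(s^2)$, where $|f|$ is the number of edges
of the face $f$.
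\item[(F3)] A finite family of simple curves, unbounded at both ends, any two
of which meet exactly once and cross there, is homeomorphic to an arrangement
of pseudolines~\cite{Go80}. By Levi's lemma, it can be extended by a further
such curve through any two points that are not on a common member. Multiple
crossings are allowed here.
\item[(F4)] Given an arrangement and finitely many points in general position,
there is a \emph{dual} arrangement, with a pseudoline $p^*$ for each point $p$
and a point $\ell^*$ for each pseudoline $\ell$, such that $p$ is above $\ell$
if and only if $p^*$ passes above $\ell^*$~\cite{Go80,AS05}.
\end{itemize}

\section{Preliminary constructions}\label{sec:lower}

Near a point where several pseudolines cross, they look like a pencil of
straight lines. We may translate these lines slightly and independently inside
a small disk, and reconnect them near its boundary. Every two of them still
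cross exactly once. We call this operation \emph{shifting}.

\paragraph{Warm-up: a grid construction for pseudo-segments.}
Let $q,t\ge2$. For $1\le i,j\le q$, let $\ell_{ij}$ be the line through
$(0,i)$ and $(1,j)$. Let $P$ be the set of points
$(\alpha/\beta,\,y/\beta)$, where $\alpha,\beta,y$ are integers with
\[
1\le\alpha<\beta\le t,\qquad\gcd(\alpha,\beta)=1,\qquad1\le y\le\beta q .
\]
Then $|P|\le t^3q$. Each $\ell_{ij}$ contains a point of $P$ for every
fraction $\alpha/\beta$, hence $\Omega(t^2)$ points of $P$.

Start a short segment at each point of $P$. At every incidence, the line can
be shifted so as to cross this segment or to miss it. With
$t=\lfloor q^{1/3}\rfloor$ we get at most $2q^2$ curves and $\Omega(q^{8/3})$
independent choices. This recovers the lower bound of~\cite{FPS24}.

\paragraph{Grid construction for a given graph.}
We now prove Theorem~\ref{thm:lower}. Constants may depend on $K$. A random
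partition of the vertices into three nearly equal parts shows that there is a
partition $V_0\cup V_1\cup W$ with $|W|=\lfloor n/3\rfloor$ and at least $m/5$
edges between $V_0$ and $V_1$. Put
\[
q=\lceil\sqrt m/100\rceil,\qquad t=\lfloor(|W|/q)^{1/3}\rfloor .
\]
For large $n$ we have $q,t\ge2$ and $|P|\le|W|$.

Give each vertex of $V_0\cup V_1$ an independent uniform label in
$\{1,\dots,q\}$. Each edge between $V_0$ and $V_1$ receives a pair of labels.
The expected number of ordered pairs of such edges that receive the same pair
of labels is at most
\[
m+2Km^{3/2}/q+m^2/q^2=O(m).
\]
By the Cauchy--Schwarz inequality, some labeling produces $\Omega(m)$ distinct
pairs $(i,j)$. For each of them select one edge and the line $\ell_{ij}$.

Place the vertices of $V_0$ with label $i$ at generic points very near
$(0,i)$, and those of $V_1$ with label $j$ very near $(1,j)$. Shift each
selected line at these two places so that it passes through the endpoints of
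its edge. Put a vertex of $W$ at every point of $P$, and place the remaining
vertices generically. There are $\Omega(mt^2)=\Omega(m^{2/3}n^{2/3})$
incidences between $W$ and the selected pseudolines.

For each $w\in W$ fix an edge $f_w$ at $w$. If a selected pseudoline contains
both ends of $f_w$, shift it off $w$. This loses at most $n$ incidences, which
is negligible because $m\ge n/2$. By (F3), add a pseudoline through the ends
of each distinct edge $f_w$, and shift it off all other vertices.

Now, at each remaining incidence, shift the selected pseudoline to one side of
$w$ or the other. Then add pseudolines for the other edges of $G$ as before,
and draw every edge along its pseudoline. The drawing is simple. For an
incidence between $w$ and the pseudoline of a selected edge $e$, the edges $e$
and $f_w$ cross for exactly one of the two choices. Different choices
therefore give different weak isomorphism classes, and
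Theorem~\ref{thm:lower} follows. \qed

\section{Encoding faces of an arrangement}\label{sec:faces}

This section proves Theorem~\ref{thm:faces}. A \emph{trapezoid} is a possibly
unbounded region bounded by at most two pseudolines and at most two vertical
lines. The first lemma is Chazelle's construction, carried out for
pseudolines.

\begin{lemma}\label{lem:tree}
There are constants $r,g\ge2$ with the following property. For any arrangement
of $n$ pseudolines and any $a\ge1$ points in general position, the plane can
be subdivided recursively into trapezoids so that every trapezoid has at most
$g$ children, there are $O(r^{2j})$ trapezoids of depth $j$, and each of them
is crossed by at most $n/r^j$ pseudolines and contains at most
$\lceil a/r^{2j}\rceil$ points.
\end{lemma}

\begin{proof}
Let $r$ be a large integer. Consider a trapezoid $\Delta$ of depth $j$ with
$X_\Delta$ crossings in its interior. Put $b=n/r^j$ and
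$p=\min\{1,5r\ln r/b\}$. Sample the pseudolines that cross $\Delta$
independently with probability $p$, and take the vertical decomposition of the
sample inside $\Delta$. Its expected size is $O(1+pb+p^2X_\Delta)$.

If $p=1$, no new trapezoid is crossed. Otherwise, note that a new trapezoid is
defined by $i\le4$ sampled pseudolines, that there are $O(b^i)$ candidates for
each $i$, and that a candidate appears only if no pseudoline crossing it is
sampled. The expected number of new trapezoids crossed by more than $b/r$
pseudolines is thus $O((r\ln r)^4r^{-5})<1/2$. Choose a sample with no such
trapezoid and with at most twice the expected size. Then add vertical cuts to
meet the bound on the number of points. This takes at most $r^2$ cuts in
$\Delta$ and at most $r^{2j+2}$ cuts at this depth in total.

The number of children is bounded because $X_\Delta\le b^2$. Since
$\sum_\Delta X_\Delta\le n^2$, the number $N_j$ of trapezoids of depth $j$
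satisfies
\[
N_{j+1}\le C(r\ln r)N_j+C(r\ln r)^2r^{2j}
\]
for an absolute constant $C$. Taking $r$ with $Cr\ln r\le r^2/2$ gives
$N_j=O(r^{2j})$.
\end{proof}

\begin{lemma}\label{lem:insert}
Let $\A$ be an arrangement of $i\ge1$ pseudolines with $b$ marked points in
general position. Suppose that the sign vectors of $\A$ and the left-to-right
order of the points are known. Then some pseudoline of $\A$ has the following
property: given the positions of the points relative to the other pseudolines,
their positions relative to this one can be specified with $O(i+b/i)$ bits.
\end{lemma}

\begin{proof}
Let $w_f$ be the number of marked points in a face $f$. When a pseudoline is
put back into the arrangement of the others, each of its edges $e$ splits one
face into two faces $f,f'$. The points in unsplit faces need no information.
In a split face, the points to the left of $e$ all lie on one side of the
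pseudoline, and so do the points to the right of $e$. We specify these two
groups and their sides with $O(1+\log(1+w_f)+\log(1+w_{f'}))$ bits. We then
spend one bit on each point of $f\cup f'$ directly above or below $e$.

Sum these costs over all edges of $\A$. A marked point is charged its single
bit at most twice. By (F2), the total is
\[
O\Bigl(i^2+b+\sum_f|f|\log(1+w_f)\Bigr)
=O\Bigl(i^2+b+\sum_f\bigl(|f|^2+w_f\bigr)\Bigr)=O(i^2+b).
\]
Take the cheapest of the $i$ pseudolines.
\end{proof}

\paragraph{The encoding.}
We may assume that exactly $a\ge1$ faces are chosen, so $a=O(n^2)$. Put a
point in each, and fix a dual arrangement by (F4). Use the subdivision of
Lemma~\ref{lem:tree} down to the least depth $J\ge0$ for which $\rho=r^J$ is
at least $(a^2/n)^{1/3}$. Put $s=\lceil a/\rho^2\rceil$, and let $L_\Delta$ be
the set of pseudolines that cross $\Delta$.

Working upward, we assign to every trapezoid a list $S_\Delta$ of at most $s$
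points. For a leaf, $S_\Delta$ consists of all its points. Given $S_\Delta$,
consider the dual pseudolines of $S_\Delta$, with the duals of $L_\Delta$ as
marked points. Delete pseudolines one at a time, each chosen by
Lemma~\ref{lem:insert}, until at most $s/g$ remain. Pass the corresponding
points to the parent, whose list is the union of what its children pass. At
the root, continue deleting until nothing remains.

The code begins with the left-to-right order of the $n$ points $\ell^*$, which
takes $O(n\log n)$ bits. For each $\Delta$ it gives the number of children,
the size of $S_\Delta$, the sign vectors of the dual arrangement of
$S_\Delta$, and the order of the deletions. By (F1) this takes $O(s^2)$ bits.
The points carry no labels of their own; they are identified by their
positions in the lists.

The rest of the code is read downward. At $\Delta$, the decoder learns
$L_\Delta$ and the position of every point of $S_\Delta$ relative to every
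member of $L_\Delta$. At the root, undoing the deletions takes
$O(\sum_{i\le s}(i+n/i))=O(s^2+n\log n)$ bits. For a child $\Delta'$ of
$\Delta$, we first state for each member of $L_\Delta$ whether it crosses
$\Delta'$, passes above it, or passes below it. The decoder already knows the
positions, relative to $L_{\Delta'}$, of the points that $\Delta'$ passed up.
Undoing the deletions at $\Delta'$ then takes
\[
O\Bigl(\sum_{s/g<i\le s}\bigl(i+|L_{\Delta'}|/i\bigr)\Bigr)
=O(s^2+|L_{\Delta'}|)
\]
bits. In the end all the sign vectors are known: a pseudoline either crosses
the leaf that contains a point, or passes on a known side of that leaf or of
one of its ancestors.

The length of the code is
\[
O\Bigl(n\log n+\sum_{j\le J}r^{2j}\bigl(s^2+n/r^j\bigr)\Bigr)
=O\bigl(n\log n+a^2/\rho^2+\rho^2+n\rho\bigr).
\]
Since $\rho=O(1+(a^2/n)^{1/3})=O(n)$, this is $O(a^{2/3}n^{2/3}+n\log n)$, and
Theorem~\ref{thm:faces} follows. \qed

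\section{Encoding simple drawings}\label{sec:upper}

\paragraph{Regions, frames and names.}
A \emph{region} is a closed disk $D$ with a base point $o\in\partial D$ and
$\nu\ge1$ vertices in its interior. An \emph{arc} is a simple curve in $D$
whose ends are vertices or points of $\partial D\setminus\{o\}$, and which
otherwise avoids the vertices and $\partial D$. It is a \emph{chord}, a
\emph{stub} or an \emph{inner arc} according as $0$, $1$ or $2$ of its ends
are vertices. Two arcs belong to the same \emph{class} if they are homotopic,
where vertex ends stay fixed, the other ends may slide in
$\partial D\setminus\{o\}$, and the curve may not pass over a vertex. A chord
is \emph{trivial} if it separates no vertex from $o$. All other arcs are
nontrivial.

A \emph{frame} consists of one curve, or \emph{spoke}, from each vertex to
$o$, the spokes being disjoint except at $o$. Cutting $D$ along a frame leaves
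a polygon with no vertices inside. Hence the class of an arc is determined by
its vertex ends and the sequence of spokes that it crosses, with directions.
Cancel immediate returns in this sequence, as well as turns around an end
vertex. We call the result, up to reversal, the \emph{name} of the class. The
order of the spokes at $o$ determines a region with a frame up to
homeomorphism. So a decoder who knows this order and the names of some classes
knows all their topological properties.

Frames will be constructed as follows. Let $H$ be a plane graph in $D$ that
contains $\partial D$ and the vertices. Take a spanning tree of its dual graph
on the faces inside $D$, rooted at a face incident with $o$. Join each vertex
to $o$ along a path of this tree, and pull the paths apart. The resulting
\emph{frame along the tree} crosses each edge of $H$ at most $\nu$ times.

\begin{lemma}\label{lem:frame}
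If two frames cross at most $h$ times, then the rule for translating names
from one to the other can be specified with $O(\nu\log(2\nu+h))$ bits.
\end{lemma}

\begin{proof}
Specify the order of the spokes in the first frame, and cut along it. The
polygon has $O(\nu)$ sides and corners, and the second frame becomes a family
of noncrossing curves between them. Remove curves that return to the same side
by isotopy, innermost first. By outerplanarity, only $O(\nu)$ pairs of sides
or corners are joined by the remaining curves. List these pairs, each with its
number of curves. Since the curves do not cross, this determines their order
along every side, and hence the second frame up to isotopy.
\end{proof}

\paragraph{Cutting a patch.}
A \emph{patch} is a region with a frame and a set of stubs and inner arcs,
such that every vertex is an end of some arc, and any two arcs share at most
one point, which is a common vertex or a crossing. Its \emph{map} is the plane
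graph formed by $\partial D$, the arcs and the spokes. The map is connected.

\begin{lemma}\label{lem:cut}
In a patch with $\nu\ge2$ vertices and $\mu$ arcs there is a simple curve
$\gamma$, from $o$ to another boundary point, that has at most $3\nu/4$
vertices on each side, crosses the arcs $O(\mu)$ times in total, and crosses
each edge of the map $O(1)$ times.
\end{lemma}

\begin{proof}
We first claim that any two generic points of $D$ can be joined by a curve
that crosses the arcs $O(\mu)$ times. Let $Z$ be a connected component of the
union of the arcs, consisting of $\mu_Z$ arcs. Connect two given points of $Z$
by a shortest sequence of arcs in which consecutive members meet. No arc meets
more than three members, so the members contain $O(\mu_Z)$ crossings. A curve
running alongside a simple path in their union crosses $O(1)$ arcs near each
crossing, and at most $2\mu_Z$ arcs near vertices altogether. Now follow any
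curve between the two points of $D$. Whenever it first meets a component, use
such a detour to reach the place where it last leaves that component. The
claim follows.

Let $f_0$ be the face of the map along one of the two boundary edges at $o$.
In the dual graph, give length $1$ to the edges that cross arcs and length $0$
to the others. Let $\tau$ be a shortest path tree rooted at $f_0$. By the
claim, every path of $\tau$ has length $O(\mu)$. The edges of the map that are
not crossed by $\tau$ form $\partial D$ together with a forest attached to it.
This forest contains all the vertices. Its complement in the interior of $D$
is an open disk $U$.

Regard the forest as an ordered tree whose root is $\partial D$, with the
order starting at the chosen boundary edge. Choose a deepest node $z$ whose
subtree contains more than $3\nu/4$ vertices. Each branch below $z$ contains
at most $3\nu/4$ vertices, and together these branches contain at least
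$\nu/4$. Hence some run of consecutive branches contains between $\nu/4$ and
$3\nu/4$ vertices.

Draw a curve very close to $z$ across the first edges of this run. It crosses
$O(\mu)$ arcs. Connect its two ends to the chosen boundary edge by disjoint
curves in $U$ that follow paths of $\tau$, and slide the nearer endpoint to
$o$. The resulting curve $\gamma$ separates the vertices of the run from all
the others, and it satisfies both bounds on crossings.
\end{proof}

\paragraph{Encoding the chords.}

\begin{lemma}\label{lem:chords}
Let $\C$ be a set of $a$ chords in a region with $\nu$ vertices, any two
crossing at most once. Let $H$ be a plane graph containing these chords, the
vertices and $\partial D$. There is a frame along a dual tree of $H$ in which
the name of each chord is determined by the set of vertices that it separates
from $o$. The set of these names can be specified with
$O(a^{2/3}\nu^{2/3}+\nu\log2\nu)$ bits.
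\end{lemma}

\begin{proof}
A curve to $o$ with the fewest possible chord crossings meets no chord twice.
Indeed, the part of the curve between two successive meetings with a chord $c$
bounds a disk together with a part of $c$. Every other chord that enters this
disk through $c$ must leave it through the curve. Rerouting the curve
alongside $c$ would therefore save at least two crossings.

Take the frame along a dual shortest path tree, where only chord crossings
count toward length. A chord then crosses exactly the spokes of the vertices
that it separates from $o$, once each. By planarity it crosses them in their
order at $o$, all in the same direction. This proves the first assertion.

To prove the second, identify $D$ with a round disk so that the chord ends are
in general position. Extend each chord outside $D$ along the straight line
through its ends. Two chords cross if and only if their ends alternate, so any
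two extended curves cross exactly once. Apply (F3), and then apply (F4) to the
vertices together with $o$. The chords become points in an arrangement of
$\nu+1$ pseudolines, and their sign vectors determine which vertices they
separate from $o$. Specify the set of sign vectors by
Theorem~\ref{thm:faces}, and specify the order of the spokes.
\end{proof}

\paragraph{Encoding noncrossing families.}
Two classes \emph{conflict} if they have no noncrossing representatives. In
the next two lemmas, $\C$ is a set of nontrivial classes in a region with
$\nu$ vertices, represented by arcs any two of which share at most one point.
Lemma~\ref{lem:crossing} is proved in the Appendix.

\begin{lemma}\label{lem:crossing}
There is a constant $c_0\ge2$ such that, if $|\C|\ge c_0\nu$, then some member
of $\C$ conflicts with at least $(|\C|/\nu)^2/c_0$ others.
\end{lemma}

\begin{lemma}\label{lem:star}
If $\C$ is known, then a set $I\subseteq\C$ of $d\ge1$ pairwise nonconflicting
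classes can be specified with $O(d+d^{2/3}\nu^{1/3})$ bits.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:crossing} implies $|\C|\le c_0\nu^2$. Specify $d$, and put
$L_0=c_0+\nu/d$. Initially all members of $\C$ are candidates. While more than
$L_0\nu$ candidates remain, take the first one, in a fixed order, that has the
most conflicts with other candidates, and record whether it belongs to $I$.
Discard it. If the answer is yes, also discard all candidates that conflict
with it.

Consider the phase in which the number of candidates lies in $(L\nu,2L\nu]$,
where $L=2^jL_0\le c_0\nu$. By Lemma~\ref{lem:crossing}, each positive answer
removes at least $L^2/c_0$ candidates. So the phase has at most $2L\nu$
answers, of which $O(\nu/L)$ are positive. They can be specified with
$O((\nu/L)\log L)$ bits. Since $\nu/L_0\le d$, the sum over all phases is
$O(d\log L_0)$. The rest of $I$ consists of at most $d$ out of at most
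$L_0\nu\le L_0^2d$ candidates, and takes another $O(d\log L_0)$ bits. Finally,
$\log L_0=O(1+(\nu/d)^{1/3})$.
\end{proof}

\paragraph{The recursion.}
We now prove Theorem~\ref{thm:upper}. Discard the isolated vertices, so that
$m\ge n/2$. Enclose a simple drawing of $G$ in a disk, and choose a frame
along any dual tree. This gives a patch whose map has $n^{O(1)}$ edges. The
names of its arcs determine the weak isomorphism class. Indeed, a name
identifies its edge by the endpoints, adjacent edges do not cross, and for two
independent edges the parity of the number of crossings depends only on their
classes.

We describe how to specify the set of names in an arbitrary patch with $\nu$
vertices and a map with $h$ edges. If $\nu=1$, there is only one possible
name. Otherwise keep one arc from each class, and let $\mu$ be the number of
arcs kept. There is at most one inner arc for each pair of vertices. The stubs
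at one vertex do not cross, and two consecutive ones enclose another vertex,
so there are at most $\nu$ of them. Thus $\mu\le2\nu^2$, and consequently
\begin{equation}\label{eq:mu}
\mu=O(\mu^{2/3}\nu^{2/3}).
\end{equation}

The curve $\gamma$ of Lemma~\ref{lem:cut} divides the region into regions
$D_1,D_2$, both with base point $o$. It divides the arcs into $O(\mu)$
\emph{pieces}. In $D_i$, choose a frame $F_i$ by applying
Lemma~\ref{lem:chords} to the pieces that are chords, where $H$ consists of
$\gamma$ and the part of the map in $D_i$. The other pieces in $D_i$, together
with $F_i$, form a smaller patch. Its map has $O(\nu h)$ edges. The union
$F_1\cup F_2$ is a frame of $D$ that crosses the old frame $O(\nu h)$ times.
The code has four parts.

\begin{enumerate}\itemsep2pt
\item The partition of the vertices, the orders of the spokes, and the
translation from $F_1\cup F_2$ to the old frame. By Lemma~\ref{lem:frame},
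this takes $O(\nu\log(\nu h))$ bits.

\item The sets of names of the chords in $D_1$ and $D_2$. By
Lemma~\ref{lem:chords}, this takes $O(\mu^{2/3}\nu^{2/3}+\nu\log\nu)$ bits.

\item The sets of names in the two smaller patches, specified recursively. At
this point the decoder knows the set $\C_i$ of all classes of nontrivial
pieces in $D_i$.

\item A description of each \emph{star}. Here every arc is assigned to one of
its end vertices, and a star is the set of arcs assigned to one vertex.
\end{enumerate}

Consider a star with $p$ pieces. Its pieces do not cross. For $i=1,2$, specify
the classes of its nontrivial pieces in $D_i$ by Lemma~\ref{lem:star}, and
give their multiplicities in unary. This determines the order of their ends
along $\partial D_i\setminus\{o\}$. To see this, lift the pieces to the
universal cover of the punctured disk, starting from a fixed lift of
$\partial D_i\setminus\{o\}$. The lifts are disjoint, so they start in the
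order of their destinations, and the destinations are determined by the
classes. Copies of the same chord are nested, so the pairing of their ends is
determined too. Insert the trivial chords into this order as matched
parentheses, and mark the ends that lie on $\gamma$. These last steps take
$O(p)$ bits.

The ends on $\gamma$ occur in the same order on both sides. The decoder can
therefore join the pieces into arcs. Concatenating their names and cancelling
gives the names of the arcs in the frame $F_1\cup F_2$, and part~1 translates
them to the old frame.

\paragraph{The length of the code.}
There are at most $\nu$ stars, and their numbers of pieces satisfy
$\sum p=O(\mu)$. By H\"older's inequality and~\eqref{eq:mu}, part~4 takes
\[
O\Bigl(\nu+\sum\bigl(p+p^{2/3}\nu^{1/3}\bigr)\Bigr)
=O\bigl(\nu+\mu^{2/3}\nu^{2/3}\bigr)
\]
bits. The recursion has depth $O(\log n)$, and the size of the map grows by a
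factor of $O(n)$ at each step. So $\log h=O(\log^2n)$ throughout. Apart from
its recursive calls, a patch therefore costs
$O(\mu^{2/3}\nu^{2/3}+\nu\log^2n)$ bits.

The patches of depth $j$ have disjoint vertex sets, each of size at most
$(3/4)^jn$. Each of their arcs contains an end of an edge of $G$, so they have
at most $2m$ arcs altogether. Summing over these patches gives
\[
\sum\mu^{2/3}\nu^{2/3}\le\Bigl(\sum\mu\Bigr)^{2/3}\Bigl(\sum\nu^2\Bigr)^{1/3}
\le(3/4)^{j/3}(2m)^{2/3}n^{2/3}.
\]
The sum over $j$ is geometric, so the whole code has
$O(m^{2/3}n^{2/3}+n\log^3n)$ bits. Since $m\ge n/2$, the first term dominates,
and Theorem~\ref{thm:upper} follows. \qed

\section{Conclusion}\label{sec:conclusion}

Independent local choices at the multiple crossings of a grid produce as many
simple drawings as any construction can, up to a constant factor in the
exponent. This holds for pseudo-segments and for regular graphs of every
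positive degree. The proof does not determine that constant factor. Three
questions remain.

\begin{enumerate}\itemsep1pt
\item Let $M_n$ be a matching with $n$ edges. Does $n^{-4/3}\log T(M_n)$
converge, and if so, to what value?

\item What is the order of $\log T(G)$ when most edges are incident with
vertices of degree much larger than $\sqrt m$? Some condition on the degrees
is necessary in Theorem~\ref{thm:lower}, since $T(K_{1,n})=1$.

\item How many intersection graphs are there if the single common point of two
curves may be a tangency? Our encoding does not apply, because homotopy
classes do not record tangencies.
\end{enumerate}

\appendix

\section{Crossings among nonhomotopic arcs}\label{sec:crossing}

We prove Lemma~\ref{lem:crossing}. At least a third of the classes are of the
same kind: inner arcs, stubs or chords. It suffices to show that $M$ classes
of one kind, with $X$ conflicting pairs, satisfy
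\begin{equation}\label{eq:cr}
M=O\bigl(\nu\sqrt{1+X/M}\,\bigr).
\end{equation}
Inner arcs form a simple drawing of a graph, in which every crossing is a
conflict by parity. For them, \eqref{eq:cr} is the classical crossing
lemma~\cite{ACNS82}, which gives $X=\Omega(M^3/\nu^2)$ when $M\ge4\nu$.

For stubs or chords, choose representatives in which every pair has the least
possible number of crossings. Hyperbolic geodesics orthogonal to the boundary
have this property; see~\cite[Ch.~1]{FM12}. Conflicting pairs then cross once,
and the other pairs do not cross. We also use a consequence of Euler's
formula: a set of noncrossing nontrivial arcs from distinct classes has
$O(\nu)$ members.

\paragraph{Splitting the conflict graph.}
A connected subgraph of the conflict graph, induced by a family with $X'\ge1$
crossings, can be broken into components of at most two thirds of its size by
deleting $O(\sqrt{X'})$ arcs. For this, put the unit weight of each arc on one
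of its crossings, apply the weighted planar separator theorem~\cite{LT79} to
the plane graph on the crossings, and delete the arcs through the separator.

Repeat this until all components have at most $s$ arcs. For each $j\ge0$, the
components that were split while their size was in
$(s(3/2)^j,s(3/2)^{j+1}]$ are disjoint, and there are at most $(2/3)^jM/s$ of
them. By the Cauchy--Schwarz inequality, $O(\sqrt{XM/s})$ arcs are deleted in
total. So for some $s=O(1+X/M)$, at least $M/2$ arcs remain. Let $s_i\le s$ be
the sizes of the remaining components. Since
$M/2\le\sqrt s\,\sum_i\sqrt{s_i}$, it is enough to prove that
$\sum_i\sqrt{s_i}=O(\nu)$. Choosing one arc from each component shows that
there are $O(\nu)$ components.

\paragraph{Stubs.}
Suppose that the stubs of component $i$ end at $n_i$ vertices, and let $d_i$
be the largest number of them at one vertex. Then $s_i\le n_id_i$. Stubs at a
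common vertex do not cross, so $\sum_id_i=O(\nu)$. Contract each component,
without its ends, to a node, and contract $\partial D$ to a node. This gives a
simple planar bipartite graph in which component $i$ has degree $n_i+1$ and
the other side has $\nu+1$ nodes. Hence $\sum_i(n_i-1)\le2\nu+2$. It follows
that $\sum_i\sqrt{s_i}\le\sum_i(n_i+d_i)=O(\nu)$.

\paragraph{Chords.}
The chords of component $i$ divide $D$ into faces. Let $c_i\ge2$ be the number
of these faces that contain a vertex or $o$. By Lemma~\ref{lem:chords},
different classes partition these $c_i$ faces differently. Extend the chords
as in the proof of that lemma, and dualize with one point from each of the
$c_i$ faces. The chords become points in different faces of an arrangement of
$c_i$ pseudolines, so $s_i\le c_i^2$.

The incidence graph between the components and the faces formed by all the
remaining chords is a tree. Its branches at component $i$ correspond to the
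faces of that component. In the subtree spanned by the at most $\nu+1$ faces
that contain a vertex or $o$, component $i$ has degree $c_i$. Hence
$\sum_i(c_i-2)\le\nu+1$, and $\sum_i\sqrt{s_i}\le\sum_ic_i=O(\nu)$. This
proves~\eqref{eq:cr} and the lemma. \qed

\begin{thebibliography}{99}\itemsep0pt

\bibitem{AS05} P.~K. Agarwal and M.~Sharir, Pseudo-line arrangements: duality,
algorithms, and applications, \emph{SIAM J. Comput.} 34 (2005), 526--552.

\bibitem{ACNS82} M.~Ajtai, V.~Chv\'atal, M.~Newborn, and E.~Szemer\'edi,
Crossing-free subgraphs, \emph{Ann. Discrete Math.} 12 (1982), 9--12.

\bibitem{BEPY91} M.~Bern, D.~Eppstein, P.~Plassmann, and F.~Yao, Horizon
theorems for lines and polygons, in \emph{Discrete and Computational
Geometry}, DIMACS Series 6, AMS, 1991, 45--66.

\bibitem{CZ22} T.~M. Chan and D.~W. Zheng, Hopcroft's problem, log* shaving,
2D fractional cascading, and decision trees, \emph{Proc. SODA 2022}.

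\bibitem{Ch93} B.~Chazelle, Cutting hyperplanes for divide-and-conquer,
\emph{Discrete Comput. Geom.} 9 (1993), 145--158.

\bibitem{CDFS24} F.~Cort\'es K\"uhnast, J.~Dallant, S.~Felsner, and
M.~Scheucher, An improved lower bound on the number of pseudoline
arrangements, \emph{Proc. SoCG 2024}, 43:1--43:18.

\bibitem{Da25} J.~Dallant, Improved bound on the number of pseudoline
arrangements via the zone theorem, arXiv:2502.20909, 2025.

\bibitem{DM20} A.~Dumitrescu and R.~Mandal, New lower bounds for the number of
pseudoline arrangements, \emph{J. Comput. Geom.} 11 (2020); arXiv:1809.03619.

\bibitem{FM12} B.~Farb and D.~Margalit, \emph{A Primer on Mapping Class
Groups}, Princeton University Press, 2012.

\bibitem{FG17} S.~Felsner and J.~E. Goodman, Pseudoline arrangements, in
\emph{Handbook of Discrete and Computational Geometry}, 3rd ed., CRC Press,
2017.

\bibitem{FPS24} J.~Fox, J.~Pach, and A.~Suk, Enumeration of intersection
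graphs of $x$-monotone curves, \emph{Proc. Graph Drawing 2024}.

\bibitem{Go80} J.~E. Goodman, Proof of a conjecture of Burr, Gr\"unbaum, and
Sloane, \emph{Discrete Math.} 32 (1980), 27--35.

\bibitem{HP24} A.~Hubard and H.~Parlier, Crossing lemmas for $k$-systems of
arcs, arXiv preprint, 2024.

\bibitem{KW82} D.~J. Kleitman and K.~J. Winston, On the number of graphs
without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{Kn92} D.~E. Knuth, \emph{Axioms and Hulls}, LNCS 606, Springer, 1992.

\bibitem{Ky13} J.~Kyn\v{c}l, Improved enumeration of simple topological
graphs, \emph{Discrete Comput. Geom.} 50 (2013), 727--770.

\bibitem{LT79} R.~J. Lipton and R.~E. Tarjan, A separator theorem for planar
graphs, \emph{SIAM J. Appl. Math.} 36 (1979), 177--189.

\bibitem{PT06} J.~Pach and G.~T\'oth, How many ways can one draw a graph?,
\emph{Combinatorica} 26 (2006), 559--576.

\end{thebibliography}
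\end{document}
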